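\documentclass[12pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\def\ZZ{\mathbb{Z}}
\def\RR{\mathbb{R}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\eu}[2]{\langle #1,#2\rangle}

\begin{document}

\title[Acyclic cluster algebras and quasi-Cartan companions]
{Acyclic cluster algebras and quasi-Cartan companions:
recognition in polynomial time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Barot, Geiss and Zelevinsky used quasi-Cartan companions to recognize the
skew-symmetrizable matrices that can be mutated to an orientation of a Dynkin
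diagram. We solve the same problem with Dynkin diagrams replaced by the diagrams
of arbitrary symmetrizable generalized Cartan matrices. Namely, we show that
mutation-acyclicity is decidable in every rank, in time polynomial in the binary
length of the matrix, and that an acyclic representative can be found within the
same time. Decidability was previously known in rank at most three and for
quivers on four vertices.
\end{abstract}

\maketitle

\section{Introduction}

Every symmetrizable generalized Cartan matrix, together with an acyclic
orientation of its diagram, gives rise to a cluster algebra. These are the
\emph{acyclic} cluster algebras, and those of finite type correspond to positive
Cartan matrices. This paper is about recognizing an acyclic cluster algebra from
any one of its exchange matrices.

We use the language of~\cite{BGZ}. Let $B$ be an $n\times n$ integer matrix which
is skew-symmetrizable: $DB$ is skew-symmetric for some
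$D=\diag(d_1,\dots,d_n)$ with positive integers~$d_i$. The directed graph
$\Gamma(B)$ has an arrow $i\to j$ whenever $B_{ij}>0$. We call $B$
\emph{connected} or \emph{acyclic} if $\Gamma(B)$ is. The \emph{mutation}
$\mu_k$ changes the signs in row and column~$k$, and replaces every other entry
$B_{ij}$ by $B_{ij}+\operatorname{sgn}(B_{ik})\max(B_{ik}B_{kj},0)$. Two matrices
are \emph{mutation-equivalent} if they are related by mutations and a relabeling
of indices, and $B$ is \emph{mutation-acyclic} if it is mutation-equivalent to an
acyclic matrix. A \emph{quasi-Cartan companion} of $B$ is a matrix $A$ such that
$DA$ is symmetric, $A_{ii}=2$, and $|A_{ij}|=|B_{ij}|$ for $i\ne j$. It is
\emph{positive} if $DA$ is positive definite. Our starting point is the main
theorem of~\cite{BGZ}.

\begin{theorem}[Barot, Geiss, Zelevinsky]\label{thm:BGZ}
The matrix $B$ is of finite type, that is, mutation-equivalent to an oriented
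Dynkin diagram, if and only if all chordless cycles of $\Gamma(B)$ are cyclically
oriented and some quasi-Cartan companion of $B$ is positive.
\end{theorem}

Dropping the positivity of the Cartan matrix leads to the following

\medskip
\noindent\emph{Recognition Problem.} Decide efficiently whether a given
skew-symmetrizable matrix is mutation-acyclic and, if it is, find an acyclic
matrix in its class.
\medskip

Several cases are known. Dias and Castonguay~\cite{DC} showed that the criterion
in Theorem~\ref{thm:BGZ} can be checked in polynomial time, and Seven~\cite{Se1}
found its analogue for affine type. Rank three is settled
in~\cite{ABBS,BBH,Se2}. The classes of acyclic quivers with at least two arrows
between any two vertices can be recognized by descent, see~\cite{FT}. Recently
Armstrong-Williams, Hirst, Jackson and Lee~\cite{AHJL} proved that
mutation-acyclicity is decidable for quivers (skew-symmetric matrices) with
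$n=4$. Their algorithm searches through $O(h^{24})$ quivers, where $h$ is the
largest entry, a bound exponential in the length of the input. They also proved
that for $n\ge4$ no finite Boolean combination of polynomial equations and
inequalities characterizes mutation-acyclicity. Thus a general answer cannot have
the exact shape of Theorem~\ref{thm:BGZ}. For $n\ge 5$ we know of no earlier
decision procedure of any complexity.

Our main result is a complete solution.

\begin{theorem}\label{thm:main}
There is a deterministic algorithm which, given a skew-symmetrizable matrix $B$
of any size with entries written in binary, decides whether $B$ is
mutation-acyclic and, if so, returns an acyclic matrix mutation-equivalent
to~$B$. Its running time is polynomial in the length of the input.
\end{theorem}

\begin{corollary}\label{cor:equiv}
For two quivers on $n$ vertices, at least one of which is mutation-acyclic,
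mutation-equivalence is decidable in time $n!$ times a polynomial in the length
of the input.
\end{corollary}

For $n=4$, the decidability in this corollary is due to~\cite{AHJL}.

The algorithm performs no mutations. Like Theorem~\ref{thm:BGZ}, it tests a
single quasi-Cartan companion. To describe the test, consider $\ZZ^n$ with an
integer bilinear form $\eu{\cdot}{\cdot}$. An ordered basis $x=(x_1,\dots,x_n)$
is \emph{exceptional} if $\eu{x_j}{x_i}=0$ for $i<j$, and each $\eu{x_i}{x_i}$ is
positive and divides $\eu{x_i}{z}$ and $\eu{z}{x_i}$ for all $z\in\ZZ^n$. It is a
\emph{Cartan basis} if moreover $\eu{x_i}{x_j}\le0$ for $i\neq j$. For an
exceptional basis, listed in any order, put
\[
B(x)_{ij}=\frac{\eu{x_j}{x_i}-\eu{x_i}{x_j}}{\eu{x_i}{x_i}}.
\]
If $x$ is a Cartan basis, then $B(x)$ is acyclic. A \emph{move} either changes
the sign of a basis vector, or replaces two consecutive vectors $(x,y)$ by
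\begin{equation}\label{eq:move}
(y,\,qy-x)\quad\text{or}\quad(px-y,\,x),\qquad
p=\frac{\eu xy}{\eu xx},\quad q=\frac{\eu xy}{\eu yy}.
\end{equation}
These two replacements are mutually inverse, and moves take exceptional bases to
exceptional bases.

To a companion $A$ of $B$ we attach the matrix $U=D(A-B)/2$ and the form
$\eu xy=x^TUy$. Suppose that $U$ is upper triangular after relabeling. Let
$e_1,\dots,e_n$ be the standard basis, and define the \emph{dual basis} by
$\eu{t_i}{e_j}=d_i\delta_{ij}$. Then
\begin{equation}\label{eq:gram}
\eu{t_i}{t_j}=d_id_j(U^{-1})_{ji}.
\end{equation}
Since $UD^{-1}$ and $D^{-1}U$ are unitriangular integer matrices,
$(t_n,\dots,t_1)$ is an exceptional basis.

\begin{proposition}\label{pr:criterion}
A connected matrix $B$ which is not of finite type is mutation-acyclic if and
only if it has a quasi-Cartan companion such that
\begin{itemize}
\item[\rm(a)] $U$ is upper triangular after relabeling, and $U^{-1}$ has
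nonnegative entries;
\item[\rm(b)] some sequence of moves takes $(t_n,\dots,t_1)$ to a Cartan basis
$\alpha$ in which all the $t_i$ have nonnegative coordinates.
\end{itemize}
In this case $B$ is mutation-equivalent to $B(\alpha)$.
\end{proposition}

This proposition is a translation of known results, mainly those of Speyer and
Thomas~\cite{ST}. By itself it decides nothing, since (b) quantifies over all
sequences of moves. Our contribution is to make it effective. We show that the
right companion can be read off from the signs of an eigenvector, and that two
eigenvectors give a linear form $\ell$ which tells us which moves to make. We
then show that, with a suitable rule, polynomially many steps suffice. Here a
step is a block of moves that can be computed at once.

\begin{example}
Let $B$ be the skew-symmetric $3\times 3$ matrix with $B_{12}=2$, $B_{23}=m$ and
$B_{31}=m+1$, where $m\ge3$. The usual descent through the weights
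$(2,m,m+1),(2,m-1,m),\dots$ takes $m$ mutations. On the other hand, take
\[
U=\begin{pmatrix}1&-2&m+1\\0&1&-m\\0&0&1\end{pmatrix},\qquad
U^{-1}=\begin{pmatrix}1&2&m-1\\0&1&m\\0&0&1\end{pmatrix},
\]
and let $\ell$ have the values $1,\,3m+1,\,3m-2$ on $t_3,t_2,t_1$. The rule of
Section~\ref{sec:reduction} stops after three steps, the values of $\ell$ on the
new bases being
\[
(2m+1,\,1,\,3m-2),\qquad(2m+1,\,2m-1,\,1),\qquad(1,1,1).
\]
The last basis is a Cartan basis for the quiver $1\rightrightarrows2\to3$. In it,
$t_3,t_2,t_1$ have coordinates $(0,0,1)$, $(m+1,m,m)$ and $(m,m-1,m-1)$.
\end{example}

Section~\ref{sec:tilting} collects what we need about hereditary algebras and
proves Proposition~\ref{pr:criterion}. Section~\ref{sec:cycles} gives an integer
version of the sign condition of~\cite{BGZ} on chordless cycles. The forms
$\ell$ are constructed in Section~\ref{sec:coxeter}. In Section~\ref{sec:proof}
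we prove Theorem~\ref{thm:main}, except for the bound on the number of steps.
That bound is a statement about exceptional sequences alone, and occupies
Section~\ref{sec:reduction}.

\begin{remark}
Several of our tools have predecessors. For quivers, $U$ is a unipotent companion
in the sense of Fomin and Neville~\cite{FN}. Lemma~\ref{lem:cycles} and its use
correspond to the winding numbers of~\cite{FN,Ne}, and modulo~$2$ the lemma is
Seven's admissibility theorem~\cite{Se3}. Lemma~\ref{lem:wild} goes back to de la
Pe\~na and Takane~\cite{PT}; we include a proof that covers valued quivers. The
forms $\ell_s$ of Section~\ref{sec:coxeter} play the role of the axis of a
Coxeter element, as used in affine type in~\cite{PS}. The reduction step is the
one from the proofs of braid transitivity by Crawley-Boevey~\cite{CB} and
Ringel~\cite{R1}. What we add to it is the pivot rule and the logarithmic bound,
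whose proof uses a product of lengths in the spirit of~\cite{AHT}.
\end{remark}

\section{Exceptional bases and tilting modules}\label{sec:tilting}

Throughout, $H$ is a finite-dimensional hereditary algebra over a finite field,
and modules are finite-dimensional. The group $K_0(H)$ carries the Euler form
$\eu XY=\dim\Hom(X,Y)-\dim\Ext^1(X,Y)$ and its symmetrization
$(x,y)=\eu xy+\eu yx$. We often write $X$ for the class of~$X$. The
indecomposable projectives and injectives are $P_i$ and $I_i$, the
Auslander--Reiten translation is $\tau$, and ${}^*$ is the vector space dual.

A module is \emph{exceptional} if it is indecomposable and has no
self-extensions. A sequence $(X_1,\dots,X_r)$ of such modules is
\emph{exceptional} if $\Hom(X_j,X_i)=\Ext^1(X_j,X_i)=0$ for $i<j$. It is
\emph{complete} if $r$ is the rank of $K_0(H)$. We use the following facts.

\begin{itemize}
\item[(E1)] The simple modules, suitably ordered, form a Cartan basis of
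$K_0(H)$. Every lattice with a Cartan basis arises in this way from a valued
quiver \cite[Section~2.1]{ST}.
\item[(E2)] A complete exceptional sequence gives an exceptional basis. The bases
obtained from the simple modules by moves are, up to signs, exactly those given
by complete exceptional sequences. A complete exceptional sequence with no
nonzero maps between distinct terms consists of the simple modules~\cite{CB,R1}.
\item[(E3)] Let $(X,Y)$ be an exceptional pair. Its closure under kernels,
cokernels and extensions is equivalent to the module category of a hereditary
algebra with two simple modules~\cite{CB,R1}. Every nonzero map $X\to Y$ is
injective or surjective \cite[Lemma~4.1]{HR}.
\end{itemize}
As $\Ext^1$ is right exact in each variable, a nonzero map in (E3) forces
$\Ext^1(X,Y)=0$. Hence, for an exceptional pair,
\begin{equation}\label{eq:sign}
\Hom(X,Y)\ne0\iff\eu XY>0,\qquad \Ext^1(X,Y)\ne0\iff\eu XY<0.
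\end{equation}

Let $B^0$ be acyclic. Write $B^0=B(\alpha)$ for a Cartan basis with
$\eu{\alpha_i}{\alpha_i}=d_i$, and take $H$ as in (E1). A \emph{seed} is a pair
$(B,c)$ obtained from $(B^0,\alpha)$ by mutations. Here $c=(c_1,\dots,c_n)$ are
the \emph{$c$-vectors}. Each of them is positive or negative with respect to
$\alpha$, and $\mu_k$ acts on them by $c_k'=-c_k$ and, for $j\ne k$,
\begin{equation}\label{eq:c}
c_j'=\begin{cases}
c_j+|B_{kj}|\,c_k&\text{if $c_k>0$ and $k\to j$, or $c_k<0$ and $j\to k$;}\\
c_j&\text{otherwise.}\end{cases}
\end{equation}
A \emph{cluster} is a set of $n$ objects of the derived category, each an
exceptional module or some $P_i[1]$, with no $\Ext^1$ between them. The clusters
consisting of modules are the basic tilting modules. In our conventions, the
results of~\cite{ST} read as follows.

\begin{itemize}
\item[(C1)] For every seed, $B=B(c)$ and $\eu{c_i}{c_i}=d_i$ (see also
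\cite{NZ}). The $c$-vectors form an exceptional basis in some order in which the
positive ones come first. If $c_i\neq c_j$ have the same sign, then
$(c_i,c_j)\le0$.
\item[(C2)] The sets of $c$-vectors of seeds are in bijection with the clusters
$\{T_1,\dots,T_n\}$, by the rule $\eu{T_i}{c_j}=-\delta_{ij}\eu{T_i}{T_i}$. Any
$n-1$ members of a cluster lie in exactly one other cluster.
\end{itemize}
In~\cite{ST} the bijection is given by the braid that reverses an exceptional
sequence. In an exceptional ordering it sends $c_i$ to $-s_n\cdots s_{i+1}c_i$,
where $s_j$ is the reflection in $c_j$, and this gives the rule in (C2).

\begin{lemma}\label{lem:model}
Let $B$ be connected, mutation-acyclic and not of finite type. Then there are a
connected representation-infinite algebra $H$ and a seed $(B,c)$ whose cluster is
a tilting module without preinjective summands.
\end{lemma}

\begin{proof}
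Take $H$ attached to an acyclic matrix $B^0$ in the class of $B$. By (C1) and
(C2), each ordered cluster has an exchange matrix. The transformation
\eqref{eq:c} changes only the $k$th vector of the dual basis, so exchanging the
$k$th member of a cluster mutates its matrix at~$k$.

The translation $\tau^{-1}$, extended by $I_i\mapsto P_i[1]\mapsto P_i$, permutes
the clusters~\cite{BMRRT}. It sends $(P_i[1])_i$ to $(P_i)_i$. These clusters have
$c$-vectors $\alpha$ and $-\alpha$, so both have the matrix~$B^0$. Since
$\tau^{-1}$ commutes with exchanges, it preserves the matrix of every ordered
cluster. A high power of $\tau^{-1}$ takes a given cluster to one consisting of
preprojective and regular modules.
\end{proof}

In the situation of the lemma, identify $K_0(H)$ with $\ZZ^n$ by $e_i=-c_i$, and
put $U_{ij}=\eu{e_i}{e_j}$. By (C1), $A=D^{-1}(U+U^T)$ is a quasi-Cartan companion
of $B$, and $U=D(A-B)/2$ is triangular after relabeling. By (C2), $t_i$ is the
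class of $T_i$. We refer to these data as a \emph{model} of~$B$.

\begin{proof}[Proof of Proposition~\ref{pr:criterion}]
In a model, $\eu{t_i}{t_j}=\dim\Hom(T_i,T_j)$. By \eqref{eq:gram}, this gives (a)
and shows that $(T_n,\dots,T_1)$ is an exceptional sequence. Then (b) follows
from (E2).

Conversely, assume (a) and (b), and realize $\alpha$ by the simple modules of an
algebra $H$. By (E2) and the nonnegativity in (b), the $t_i$ are the classes of
the terms $T_i$ of a complete exceptional sequence. By (a), \eqref{eq:gram} and
\eqref{eq:sign}, there are no extensions between the $T_i$. So they form a
cluster, and its $c$-vectors are the $-e_i$. The matrix of this seed is
$D^{-1}(U^T-U)=B$.
\end{proof}

\section{Mutations and chordless cycles}\label{sec:cycles}

Let $(B,c)$ be a seed. By (C1), $(c_i,c_j)=\pm d_iB_{ij}$ for $i\ne j$. Call an
arrow $i\to j$ \emph{marked} if $(c_i,c_j)>0$. Put $w(i\to j)=1$ for marked arrows
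and $w(i\to j)=0$ for the others.

If $i\to j$ is unmarked, then $\eu{c_i}{c_j}<0$, so $c_i$ precedes $c_j$ in the
order of (C1). If it is marked, then $c_j$ precedes $c_i$, and (C1) gives
$c_i<0<c_j$. In particular, a path $i\to k\to j$ contains at most one marked
arrow. Also, the arrows occurring in \eqref{eq:c} are unmarked, so in the first
case of that formula $c_j$ is reflected in~$c_k$.

For a cycle $Z$ with a direction of traversal, let $w(Z)$ be the sum of $w$ over
the forward arrows minus its sum over the backward arrows.

\begin{lemma}\label{lem:cycles}
Let $Z$ be a chordless cycle in $\Gamma(B)$. If $Z$ is cyclically oriented and
traversed along its arrows, then $w(Z)=1$. If $Z$ is not cyclically oriented,
then $w(Z)=0$.
\end{lemma}

\begin{proof}
Consider a path $i\to k\to j$ and mutate at $k$. For either sign of $c_k$,
formula \eqref{eq:c} gives
\begin{equation}\label{eq:path}
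(c_i',c_j')=(c_i,c_j)\pm d_iB_{ik}B_{kj},
\end{equation}
with the plus sign exactly when the path contains a marked arrow. We use
induction on the length of $Z$, for all seeds at once.

\smallskip\noindent{\bf Case 1.} $Z$ is a triangle. If it is cyclically oriented,
any two of its arrows are consecutive, so at most one is marked. At least one is,
since unmarked arrows go forward in a linear order. Otherwise $Z$ consists of
$i\to k\to j$ and $i\to j$. Then $B'_{ij}=B_{ij}+B_{ik}B_{kj}$, so the two terms
on the right of \eqref{eq:path} have the same sign. This says that
$w(i\to j)=w(i\to k)+w(k\to j)$.

\smallskip
Now let $Z$ have length at least four. A mutation at $k\in Z$ changes neither the
direction nor the marking of an arrow of $Z$ not incident to $k$. Indeed, such an
arrow has an endpoint $l$ with $(c_l,c_k)=0$.

\smallskip\noindent{\bf Case 2.} $Z$ contains a path $i\to k\to j$. By
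\eqref{eq:path}, $\mu_k$ creates an arrow $i\to j$ with value
$w(i\to k)+w(k\to j)$. Removing $k$ leaves a shorter chordless cycle with the
same value of $w$. It is cyclically oriented exactly when $Z$ is.

\smallskip\noindent{\bf Case 3.} Every vertex is a source or a sink of $Z$.
Mutation at any $k\in Z$ just reverses the two arrows of $Z$ at $k$. If the
$c$-vectors of both neighbors are reflected, these arrows are unmarked before and
after. Otherwise neither is reflected, and both markings are switched. The two
arrows point in opposite directions along $Z$, so $w(Z)$ is unchanged either way.
The new cycle is not cyclically oriented and falls under Case~2.
\end{proof}

\section{Properties of the Coxeter transformation}\label{sec:coxeter}

In this section $H$ is connected and representation-infinite. The Coxeter
transformation $\Phi$ is defined by $\eu xy=-\eu y{\Phi x}$. It preserves the
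Euler form and is induced by $\tau$ on the derived category; in particular
$\Phi P_i=-I_i$. If $E$ is the matrix of the Euler form in any basis, then
\begin{equation}\label{eq:pencil}
\lambda E+E^T=E(\lambda-\Phi).
\end{equation}
We define two linear forms $a,b$ and a family $\ell_s$, $s\in\RR$, on
$K_0(H)\otimes\RR$.

\smallskip\noindent{\bf The tame case.} Suppose that $(\cdot,\cdot)$ is positive
semidefinite. By~\cite{DR}, its radical is spanned by a positive vector $\delta$,
the eigenvalues of $\Phi$ are roots of unity, and the class of every regular
module has a finite $\Phi$-orbit. By \eqref{eq:pencil}, the fixed space of $\Phi$
is $\RR\delta$. So the image of $\Phi-1$ is the hyperplane $\eu\delta x=0$, which
contains $\delta$. Choose $\eta$ with $\Phi\eta=\eta+\delta$, and put
\[
\rho=1,\qquad a(x)=\eu x\eta,\qquad b(x)=\eu x\delta,\qquad \ell_s=a+sb.
\]
Then $b\circ\Phi=b$ and $a\circ\Phi^{-1}=a+b$, and $b$ is positive on
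preprojective modules.

If $X\ne0$ is regular, the sum over its orbit is a positive multiple of $\delta$.
Hence $b(X)=0$, and $a(X)$ has the sign of $a(\delta)$. From
$\eu\eta{\Phi\eta}=-\eu\eta\eta$ we get
$a(\delta)=-\eu\eta\delta=2\eu\eta\eta>0$. Thus $a(X)>0$.

\smallskip\noindent{\bf The wild case.} Suppose that $(\cdot,\cdot)$ is
indefinite. By Ringel's theorem~\cite{R2}, the spectral radius $\rho$ of $\Phi$
exceeds $1$ and is a simple eigenvalue, and all other eigenvalues have smaller
modulus.

In the basis of simple modules write $E=\Delta-R$, with $\Delta$ diagonal and
$R\ge0$ strictly triangular. For $\lambda>0$, let $r(\lambda)$ be the
Perron--Frobenius eigenvalue of the irreducible nonnegative matrix
$\Delta^{-1}(\lambda R+R^T)/(1+\lambda)$. We have $r(1)>1$ by indefiniteness, and
$r(\lambda)\to0$ as $\lambda\to\infty$. The matrix \eqref{eq:pencil} is singular
when $r(\lambda)=1$ and invertible when $r(\lambda)<1$. So the largest solution of
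$r(\lambda)=1$ is $\rho$. Consequently $\rho E+E^T$ and its transpose have kernel
vectors $y^+$ and $y^-$ with positive coordinates, and
$\Phi y^\pm=\rho^{\pm1}y^\pm$. Comparing with $2\times2$ principal submatrices, we
also obtain
\begin{equation}\label{eq:entries}
E_{ij}^2\le E_{ii}E_{jj}(1+\rho)^2/\rho .
\end{equation}
Put
\[
a(x)=\eu{y^-}x,\qquad b(x)=\eu x{y^+},\qquad \ell_s=\rho^{-s}a+\rho^sb .
\]
Then $a\circ\Phi=\rho a$ and $b\circ\Phi=\rho^{-1}b$.

\begin{lemma}\label{lem:wild}
In the wild case, $\eu{y^-}{y^+}>0$. Furthermore, $a<0<b$ on nonzero
preprojective modules, and $a,b>0$ on nonzero regular modules.
\end{lemma}

\begin{proof}
Since $y^\pm$ are positive, $a(I_i)>0$ and $b(P_i)>0$. Applying powers of $\Phi$
gives the claim for preprojective modules, and shows that $a>0$ on preinjective
ones. By Ringel's theorem, $a(y^+)\ne0$ and
$\rho^{-m}\Phi^mx\to a(x)y^+/a(y^+)$ as $m\to\infty$. Taking $x=I_i$ shows that
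$a(y^+)>0$. Taking $x$ regular then shows that $a(x)\ge0$.

A quotient of a regular module has no preprojective summand, so $a\geq0$ on it.
Therefore, if $Y$ is regular and $a(Y)=0$, then $a$ vanishes on all regular
submodules of~$Y$.

Suppose that $X\ne0$ is regular with $a(X)=0$, and choose it of minimal length.
Let $f\colon\tau^mX\to X$ be nonzero, where $m\in\ZZ$. Its image is regular, so $f$
is onto by minimality. Its kernel $K$ has no preinjective summand, and $a$
vanishes on $K$ and on the regular part of $K$. Hence $K$ is regular. Powers of
$\tau$ preserve short exact sequences of regular modules, so we get
$0\to\tau^{-m}K\to X\to\tau^{-m}X\to0$. By minimality $K=0$, and
$\tau^mX\cong X$. If $m\neq0$, the sum over the orbit is a nonzero nonnegative
vector fixed by $\Phi$. This forces $r(1)=1$, which is false.

Thus $\Hom(\tau^mX,X)=0$ for all $m\ne0$. By the Auslander--Reiten formula,
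\[
\eu{\tau^mX}X=\dim\Hom(\tau^mX,X)-\dim\Hom(\tau^{-m-1}X,X),
\]
which is positive for $m=0$ and zero for $m>0$. So the classes of
$X,\tau X,\dots,\tau^nX$ have a nonsingular Gram matrix, which is impossible in
rank~$n$. This proves $a>0$ on regular modules. Passing to the opposite algebra
interchanges $a$ and~$b$.
\end{proof}

In both cases we have now established the following properties.
\begin{itemize}
\item[(L1)] $\ell_s\circ\Phi^{-1}=\ell_{s+1}$.
\item[(L2)] Every $\ell_s$ is positive on nonzero regular modules.
\item[(L3)] Each function $s\mapsto\ell_s(P_i)$ is strictly increasing and has a
zero $\sigma_i$.
\end{itemize}

\begin{proposition}\label{pr:slice}
Suppose that $s\notin\sigma_i+\ZZ$ for all $i$. Then $H$ is derived equivalent to
a hereditary algebra $H'$ such that, under the induced identification
$K_0(H)=K_0(H')$, the form $\ell_s$ is positive on all nonzero $H'$-modules.
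\end{proposition}

\begin{proof}
Since $\Phi$ is induced by a derived autoequivalence, (L1) lets us shift $s$ by
an integer. So assume $s<\sigma_i$ for all $i$, and write $\ell=\ell_s$. Then
$\ell$ is negative on projective modules and positive on regular and preinjective
ones. It vanishes on no indecomposable module and is negative on only finitely
many.

Consider the torsion pair $(\mathcal T,\mathcal F)$ in which $\mathcal T$
consists of the modules with $\ell\ge0$ on all quotients, and $\mathcal F$ of
those with $\ell<0$ on all nonzero submodules. We claim that
$\tau\mathcal F\subset\mathcal F$. If not, there are an indecomposable
nonprojective $F\in\mathcal F$ and an indecomposable $V\subset\tau F$ with
$\ell(V)>0$. Both are preprojective, and $\ell(\tau^{-1}V)>0$ by (L1) and (L3).
Apply $\Hom(H^*,-)$ to $0\to V\to\tau F\to C\to0$. Since
$\Ext^1(H^*,-)=\tau^{-1}$ and $\Hom(H^*,\tau F)=0$, we get an exact sequence
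\[
0\to\Hom(H^*,C)\to\tau^{-1}V\to F .
\]
Only the injective summands of $C$ contribute to $\Hom(H^*,C)$, so this module is
projective and has $\ell\le0$. The image of $\tau^{-1}V$ is then a submodule of
$F$ with $\ell>0$. This contradiction proves the claim.

It follows that $\Ext^1(F,X)\cong\Hom(X,\tau F)^*=0$ for $F\in\mathcal F$ and
$X\in\mathcal T$. So every indecomposable module lies in $\mathcal T$ or in
$\mathcal F$, according to the sign of $\ell$. In particular,
\begin{equation}\label{eq:closed}
\Hom(X,Y)=0\quad\text{for indecomposable $X,Y$ with $\ell(X)>0>\ell(Y)$.}
\end{equation}

If some indecomposable module has $\ell<0$, then by \eqref{eq:closed} so does an
indecomposable projective mapping to it, and so does a simple submodule $P$ of
the latter. The module $P$ is projective. The reflection at $P$ is a derived
equivalence with a hereditary algebra whose indecomposable modules are the old
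ones, with $P$ replaced by $P[1]$. We have $\ell(P[1])>0$, and $P[1]$ has no
nonzero maps to the old modules. So \eqref{eq:closed} persists, and there is one
fewer indecomposable module with $\ell<0$. After finitely many reflections there
are none.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

Let $x$ be an exceptional basis of $\ZZ^n$. A linear form
$\ell\colon\ZZ^n\to\ZZ$ will be called a \emph{length} for $x$ if there is an
isometry $\ZZ^n\cong K_0(H')$, with $H'$ hereditary, under which $x$ consists of
the classes of a complete exceptional sequence of modules, and $\ell$ is positive
on all nonzero modules. The theorem rests on two statements. In neither of them
is the algebra $H'$ given to the algorithm.

\begin{lemma}\label{lem:key}
Let $B$ be connected, mutation-acyclic and not of finite type. From $B$ alone one
can compute in polynomial time the matrix $U$ of a model, and $n+1$ linear forms
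of which at least one is a length for $(t_n,\dots,t_1)$.
\end{lemma}

\begin{proposition}\label{pr:reduction}
Given a bilinear form, an exceptional basis $x$ and a length for $x$, one can
compute in polynomial time a Cartan basis in which all the $x_i$ have nonnegative
coordinates. On any input, valid or not, the procedure changes the basis only by
compositions of moves.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Mutations act separately on connected components, so let $B$ be connected. By
Theorem~\ref{thm:BGZ} and~\cite{DC}, we can test in polynomial time whether $B$ is
of finite type, and if so obtain a positive companion. In that case the Dynkin
type of $B$ is the type of the root system generated by the companion
\cite[Remark~1.7, Proposition~2.9]{BGZ}. We find it by listing the $O(n^2)$ roots,
and return any orientation of the Dynkin diagram.

Otherwise, run the procedure of Lemma~\ref{lem:key}, and check that its output
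$U$ comes from a companion satisfying condition (a) of
Proposition~\ref{pr:criterion}. Then run the procedure of
Proposition~\ref{pr:reduction} with each of the $n+1$ forms. Abandon any run that
meets an undefined operation or exceeds the polynomial time bound for valid
inputs. If some run ends with a Cartan basis $\alpha$ in which the $t_i$ have
nonnegative coordinates, accept and return $B(\alpha)$. In all other cases reject.

By Proposition~\ref{pr:criterion}, an accepted matrix is mutation-equivalent to
$B(\alpha)$. By the two statements above, every mutation-acyclic matrix is
accepted.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:equiv}]
Apply the theorem to both quivers. We may assume that it returns two acyclic
quivers. By \cite[Corollary~4 and its proof]{CK}, these are equivalent exactly
when some relabeling makes them related by mutations at sinks and sources. Two
acyclic orientations of the same weighted graph are so related exactly when, on
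each cycle, they have the same difference between the numbers of forward and
backward edges~\cite{Pr}. It is enough to check this on a basis of the cycle
space, for each of the $n!$ relabelings.
\end{proof}

We turn to Lemma~\ref{lem:key}. Below, ``$\poly$'' stands for a quantity bounded
by a fixed, effectively computable polynomial in the length of the input. A
matrix $D$ with entries at most $2^{\poly}$ is found by going along a spanning
tree. We use standard facts on exact computation~\cite{BPR}. Let $f\ne0$ and $g$
be integer polynomials of degree $\poly$ with coefficients at most $2^{\poly}$,
and let $\rho$ be the largest real root of $f$. Then the sign of $g(\rho)$, and
$\poly$ binary digits of it, can be computed in polynomial time. Moreover,
\begin{equation}\label{eq:gap}
g(\rho)=0\qquad\text{or}\qquad 2^{-\poly}\le|g(\rho)|\le2^{\poly}.
\end{equation}
Determinants of matrices of such polynomials are also computable in polynomial
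time.

\begin{proof}[Proof of Lemma~\ref{lem:key}]
Fix a model of $B$, with marking $w$ as in Section~\ref{sec:cycles}. Knowing $w$
is the same as knowing $A$ and $U$.

\smallskip\noindent{\bf Step 1.} \emph{Finding $w$ up to a coboundary.}
Order the edges of $\Gamma(B)$ as in \cite[Proposition~5.3]{BGZ}. Start with a
spanning tree, and then always add an edge whose endpoints are closest in the
graph built so far. The new edge and a shortest path between its endpoints form a
chordless cycle of $\Gamma(B)$. Define an integer function $w'$ on the arrows to
be zero on the tree, and on each further edge so that this cycle satisfies the
conclusion of Lemma~\ref{lem:cycles}.

There are integers $h_i$, with $|h_i|<n$, such that
\begin{equation}\label{eq:cob}
w'(i\to j)=w(i\to j)+h_j-h_i
\end{equation}
on the tree. By Lemma~\ref{lem:cycles} and induction along the list of edges,
\eqref{eq:cob} holds for all arrows.

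\smallskip\noindent{\bf Step 2.} \emph{Finding $w$.}
Define a matrix $M(\lambda)$ of Laurent polynomials by $M_{ii}=(1+\lambda)d_i$,
by
\[
M_{ij}=d_iB_{ij}(-\lambda)^{1-w'(i\to j)},\qquad
M_{ji}=-d_iB_{ij}(-\lambda)^{w'(i\to j)}
\]
for each arrow $i\to j$, and by zeros elsewhere. With $w$ in place of $w'$, these
formulas give $\lambda U+U^T$. So \eqref{eq:cob} and \eqref{eq:pencil} yield
\[
M(\lambda)=G(\lambda)\,U(\lambda-\Phi)\,G(\lambda)^{-1},\qquad
G(\lambda)=\diag\bigl((-\lambda)^{h_i}\bigr).
\]
Hence $\rho$ is the largest real root of the polynomial $\det M(\lambda)$. This
tells us whether $H$ is tame or wild. Recall that the $i$th coordinate of any
$y\in\RR^n$ is $\eu{t_i}y/d_i$, and that each $T_i$ is preprojective or regular.

If $\rho>1$, the coordinates $b(t_i)/d_i$ of $y^+$ are positive by
Lemma~\ref{lem:wild}. The kernel of $M(\rho)$ is spanned by $G(\rho)y^+$, and also
by any nonzero column of the adjugate matrix. Let $\varepsilon_i$ be the sign of
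the $i$th entry of such a column.

If $\rho=1$, solve the rational linear system
\[
M(\lambda)z(\lambda)\equiv0\pmod{(\lambda-1)^2},\qquad
z(\lambda)=z_0+(\lambda-1)z_1,\quad z_0\neq0 .
\]
Its solutions are the multiples of $G(\lambda)(\delta+(\lambda-1)\eta)$ by units
modulo $(\lambda-1)^2$. For each $i$, either $b(t_i)>0$, or $b(t_i)=0$ and
$a(t_i)>0$. So each coordinate of $\delta+(\lambda-1)\eta$ has a positive lowest
coefficient in powers of $\lambda-1$. Let $\varepsilon_i$ be the sign of the
lowest nonzero coefficient of the $i$th coordinate of a solution.

In both cases $\varepsilon_i=\pm(-1)^{h_i}$, with a common sign. Since $w$ takes
only the values $0$ and $1$, it is determined by
$(-1)^{w(i\to j)}=\varepsilon_i\varepsilon_j(-1)^{w'(i\to j)}$.

\smallskip\noindent{\bf Step 3.} \emph{Finding a real form.}
We now know $U$, $\Phi$ and the $t_i$. In the tame case, compute $\delta$ as a
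nonzero rational fixed vector of $\Phi$ with nonnegative coordinates, and then a
rational $\eta$. Add a multiple of $\delta$ to $\eta$ so that $a(t_i)>0$ for all
$i$.

In the wild case, take for $y^+$ and $y^-$ a nonzero column and a nonzero row of
the adjugate of $\rho U+U^T$. Their signs are fixed by $b(t_i)>0$ and
$\eu{y^-}{y^+}>0$. Multiply $y^+$ by a power of $2$ so that $a(t_i)+b(t_i)>0$ for
all $i$. By \eqref{eq:gap}, a factor $2^{\poly}$ suffices.

In both cases $0<\ell_s(t_i)\le2^{\poly}$ for $0\le s\le1$. Among the values
$s=j/(n+1)$, $0\le j\le n$, at least one has distance at least $1/(2n+2)$ from all
$n$ sets $\sigma_i+\ZZ$. Fix such an $s$, and let $H'$ be given by
Proposition~\ref{pr:slice}. In the derived category each $T_i$ is a shift of an
$H'$-module, and the shift is even because $\ell_s(t_i)>0$. These modules form a
complete exceptional sequence with classes $t_n,\dots,t_1$. In the tame case
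$\ell_s$ is rational, and clearing denominators gives a length.

\smallskip\noindent{\bf Step 4.} \emph{Rounding in the wild case.}
We claim that $\ell_s(S)\ge2^{-\poly}$ for every simple $H'$-module $S$. Up to
sign, the class of $S$ is that of a regular $H$-module or has the form
$\Phi^mP_i$. By Lemma~\ref{lem:wild}, the number $\kappa=|a(S)b(S)|^{1/2}$ is
nonzero. In the first case $\ell_s(S)\ge2\kappa$. In the second case, for some
$\sigma\in\sigma_i+\ZZ$,
\[
\ell_s(S)=2\kappa\sinh\bigl(|s-\sigma|\log\rho\bigr)\ge\frac{\kappa\log\rho}{n+1}.
\]
By \eqref{eq:gap}, $\rho-1\ge2^{-\poly}$. So it remains to bound $\kappa$ from
below.

Let $E'$ be the Euler matrix of $H'$ in the basis of simple modules. Its diagonal
entries are positive integers with product $\det U=d_1\cdots d_n$. By
\eqref{eq:entries}, applied to $H'$, all its entries are at most $2^{\poly}$ in
absolute value. The ratio $a(S)b(S)/\eu{y^-}{y^+}$ does not depend on the scaling
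of $y^\pm$, so it can be evaluated using a row and a column of the adjugate of
$\rho E'+E'^T$. By \eqref{eq:gap}, its absolute value is at least $2^{-\poly}$.
For the vectors chosen in Step~3 we have $\eu{y^-}{y^+}\ge2^{-\poly}$ as well.
Hence $\kappa\ge2^{-\poly}$, which proves the claim.

The coordinates of $t_i$ in the basis of simple $H'$-modules are nonnegative, so
they are at most $\ell_s(t_i)/\min_S\ell_s(S)\le2^{\poly}$. By Cramer's rule, each
simple module has class $\sum m_it_i$ with $\sum|m_i|\le2^{\poly}$. Choose
integers $\ell(t_i)$ with $|\ell(t_i)-2^K\ell_s(t_i)|\le1$. The resulting linear
form satisfies $\ell(S)\ge2^K\ell_s(S)-\sum|m_i|$, and this is positive for a
suitable $K=\poly$ fixed in advance. So $\ell$ is a length.

The procedure outputs the forms obtained in this way from all $n+1$ values
of~$s$.
\end{proof}

\section{Reduction of exceptional sequences}\label{sec:reduction}

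It remains to prove Proposition~\ref{pr:reduction}. Let $(X_1,\dots,X_n)$ be a
complete exceptional sequence over any hereditary algebra, and let $\ell$ be an
integer linear form which is positive on nonzero modules. We call $\ell(X)$ the
length of $X$, and put $\Pi=\prod_i\ell(X_i)$. Two distinct terms are
\emph{linked} if there is a nonzero map between them. By \eqref{eq:sign}, this can
be read off from the Euler form. As long as some terms are linked, we perform the
following \emph{step}.

\begin{itemize}
\item[(1)] Among the terms linked to some other term, choose one of minimal
length. Call it the \emph{pivot}~$S$.
\item[(2)] Choose a term $Y$ linked to $S$ and nearest to it in the sequence. Move
$S$ next to $Y$ by transpositions.
\item[(3)] Replace these two terms by the exceptional pair $(V,W)$ of simple
objects of the subcategory that they generate, as in (E3).
\end{itemize}

To justify (2), suppose that $S$ precedes $Y$. Since $\ell(S)\le\ell(Y)$, a
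nonzero map $S\to Y$ is injective by (E3). If $Z$ lies between $S$ and $Y$, then
$\Ext^1(Y,Z)=0$, and hence $\Ext^1(S,Z)=0$. Also $\Hom(S,Z)=0$ by the choice of
$Y$. So $S$ and $Z$ are orthogonal in both directions, and transposing them is a
composition of moves. The case where $Y$ precedes $S$ is dual. By (E2) in rank
two, (3) is a composition of moves too.

\begin{theorem}\label{thm:steps}
Any $n^3$ consecutive steps divide $\Pi$ by at least $2$. Hence the process stops
after at most $n^3(1+\log_2\Pi)$ steps.
\end{theorem}

We first describe the effect of (3). The two old terms are linked, so they are
not both simple in the subcategory. An exceptional object which is not simple has
both $V$ and $W$ as composition factors. If neither old term is simple, then
$\Pi$ is divided by at least $4$, because
$(\ell(V)+\ell(W))^2\ge4\ell(V)\ell(W)$.

Otherwise the simple term is the shorter one, that is, the pivot. In the
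subcategory, $W$ is projective, $V$ is injective, and $Y$ is an extension of a
power of $V$ by a power of $W$. Since $S$ and $Y$ form a basis of the lattice
spanned by $V$ and $W$, the simple object $Y'$ other than $S$ occurs in $Y$ just
once. So, for some $m\ge1$, the step has one of two forms:
\begin{align}
(S,Y)&\mapsto(Y',S),& 0\to S^m\to Y\to Y'\to0;\label{eq:sub}\\
(Y,S)&\mapsto(S,Y'),& 0\to Y'\to Y\to S^m\to0.\label{eq:quot}
\end{align}
We say that such a step \emph{modifies} $Y$, and we regard $Y'$ as the same term
of the sequence at a later time. In all cases $\Pi$ decreases.

Call a run of consecutive steps \emph{slow} if, in total, it divides $\Pi$ by less
than $2$. All its steps have the form \eqref{eq:sub} or \eqref{eq:quot}, and each
term keeps more than half of its length between any two moments of the run.

\begin{lemma}\label{lem:pivot}
In a slow run, a term that has served as a pivot is never modified afterwards.
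\end{lemma}

\begin{proof}
Consider a moment at which $S$ is chosen as the pivot. Let $\mathcal S$ consist of
$S$ and all the terms that are shorter than $S$ at that moment. By rule (1), no
two members of $\mathcal S$ are linked. Suppose that some member of $\mathcal S$
is modified from then on, and take the first such step. Let it modify $Y$ using
the pivot $S'$. The length of $Y$ drops by at least $\ell(S')$, so
$\ell(S')<\ell(Y)/2\le\ell(S)/2$. At the earlier moment the term $S'$ was
therefore shorter than $S$, so it belongs to $\mathcal S$. Neither $S'$ nor $Y$
has changed since then, so they are not linked. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:steps}]
It suffices to show that a slow run has fewer than $n^3$ steps. Divide it into
stages, starting a new stage whenever a term serves as a pivot for the first time.
During the $k$th stage, the set $\mathcal P$ of pivots used so far has $k$
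elements. By Lemma~\ref{lem:pivot} they do not change, and each step modifies one
of the other $n-k$ terms.

Give $\mathcal P$ the partial order generated by $S'\prec S$ whenever
$\Ext^1(S',S)\ne0$. Every exceptional sequence occurring in the stage lists
$\mathcal P$ compatibly with this order. For a term $Y\notin\mathcal P$, let
$I(Y)\subset\mathcal P$ be the lower set generated by those $S'$ with
$\Hom(S',Y)\ne0$. Let $J(Y)\subset\mathcal P$ be the upper set generated by those
$S'$ with $\Hom(Y,S')\ne0$.

Consider a step \eqref{eq:sub}. All members of $I(Y)$ precede $Y$, and $S$ does so
immediately. Hence $S$ is maximal in $I(Y)$, and $I(Y)-\{S\}$ is a lower set.
Suppose that $\Hom(S',Y')\ne0$ for some $S'\in\mathcal P$. Then $S'\ne S$, because
$(Y',S)$ is an exceptional pair. The exact sequence
\[
\Hom(S',Y)\to\Hom(S',Y')\to\Ext^1(S',S^m)
\]
shows that $\Hom(S',Y)\ne0$ or $S'\prec S$. Therefore $I(Y')\subset I(Y)-\{S\}$.
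Also $J(Y')\subset J(Y)$, since $Y'$ is a quotient of $Y$. Dually, a step
\eqref{eq:quot} gives $J(Y')\subset J(Y)-\{S\}$ and $I(Y')\subset I(Y)$.

Thus $|I(Y)|+|J(Y)|$ drops whenever $Y$ is modified, and this can happen at most
$2k$ times in the stage. The number of steps in the run is at most
\[
\sum_{k=1}^n2k(n-k)=\frac{n^3-n}3<n^3 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr:reduction}]
Run the process above. When it stops, the classes form a Cartan basis by
\eqref{eq:sign}. At each step the old classes are nonnegative combinations of the
new ones. By Theorem~\ref{thm:steps}, the number of steps is polynomial. It
remains to carry out each step in polynomial time using only classes.

Let $L=\max_i\ell(x_i)$. No step increases the maximal length, so after each step
the terms have coordinates between $0$ and $L$ in the basis of simple modules. By
Cramer's rule, their coordinates in the initial basis $x$ are at most $n!\,L^n$ in
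absolute value. Parts (1) and (2) need only $\ell$ and the Euler form. We check
orthogonality before each transposition.

For (3), let $z_0,z_1$ be the classes of the linked pair. Iterating the moves
\eqref{eq:move} in both directions gives pairs $(z_m,z_{m+1})$, $m\in\ZZ$, with
\[
\eu{z_m}{z_{m+1}}=\eu{z_0}{z_1}>0,\qquad z_{m+2}+z_{m-2}=(pq-2)z_m .
\]
By (E2) in rank two, these are, up to signs, the exceptional pairs of the
subcategory. By (E2) and \eqref{eq:sign}, such a pair represents $(V,W)$ exactly
when $\ell(z_m)$ and $\ell(z_{m+1})$ have opposite signs. So we only have to
locate a sign change.

If $pq\le3$, the sequence $(z_m)$ has period at most $12$. If $pq=4$, its even
and odd terms form two arithmetic progressions, and the sign change is found by
division. If $pq\ge5$, the recurrence shows that the coordinates of $z_m$ with
respect to $V$ and $W$ grow exponentially with the distance from the sign change.
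The coordinates of $z_0$ are at most $L$, so the sign change occurs at some
$|m|=O(1+\log L)$, and a direct search finds it.
\end{proof}

This finishes the proof of Theorem~\ref{thm:main}.

\begin{remark}
Outside finite type, the algorithm returns more than $B(\alpha)$. The coordinates
of the $t_i$ in the basis $\alpha$ are the dimension vectors of a tilting module
with exchange matrix $B$, and those of the $-e_i$ are its $c$-vectors. It does not
list a sequence of mutations, and it does not decide mutation-equivalence of two
matrices neither of which is mutation-acyclic.
\end{remark}

\end{document}
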